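\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\wt}{\widetilde}
\newcommand{\lf}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[defin]{Remark}

\title{A Boone--Higman theorem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group is amenable and has solvable word problem if and only if it embeds in a simple amenable group $S$ for which some semidirect product $S\rtimes\Z$ is finitely presented. All proper quotients of $S\rtimes \Z$ can be taken to be cyclic. The proof combines a method for building finite presentations that preserves amenability with a self-similar construction over an infinite alphabet.
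\end{abstract}

\section{Introduction}

The first infinite, finitely generated, simple amenable groups were found inside topological full groups, through the work of Matui \cite{Matui} and of Juschenko and Monod \cite{JM}. This raised the question of which amenable groups occur as subgroups of such examples. Matte Bon \cite{MB} proved that all bounded automaton groups do, and Kionke and Schesler \cite{KS} proved the same for all finitely generated residually finite amenable groups. These results rely on finite quotients of the given group, and they do not provide finite presentations. An infinite, finitely presented, simple amenable group was constructed only very recently \cite{OA1}, as a specific group of polygon exchanges.

Finite presentations bring the word problem into play. By the theorem of Boone and Higman \cite{BH}, a finitely generated group has solvable word problem exactly when it embeds in a simple subgroup of a finitely presented group. Their conjecture that the simple group can itself be finitely presented is proved in \cite{OA2}. These embeddings destroy amenability: the first uses amalgamated products and HNN extensions, and the simple groups of the second contain Thompson's group $V$.

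We show that the Boone--Higman theorem holds within the class of amenable groups, with a finitely presented group that differs from the simple one only by a cyclic quotient.

\begin{thm}\label{T: main}
For a finitely generated group $G$ the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is amenable and has solvable word problem.
\item[(ii)] There is a finitely presented amenable group $E$ whose commutator subgroup $E'$ is simple, contains a copy of $G$, and satisfies $E/E'\cong\Z$.
\end{itemize}
Moreover, $E$ can be chosen so that each of its non-trivial normal subgroups contains $E'$.
\end{thm}

The group $G$ need not be finitely presented or residually finite. The theorem applies, for example, to all amenable automaton groups, to all finitely generated solvable groups with solvable word problem, and to all finitely generated, recursively presented, simple amenable groups.

A finitely presented group with a smallest non-trivial normal subgroup is isolated in the space of marked groups, and isolated groups have solvable word problem \cite{CGP}. Hence:

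\begin{cor}
The finitely generated subgroups of isolated amenable groups are exactly the finitely generated amenable groups with solvable word problem.
\end{cor}

Our group $E'$ is not finitely generated, and we do not settle whether every $G$ as in (i) embeds in a finitely presented \emph{simple} amenable group. Remark \ref{R: limit} explains why the cyclic quotient cannot be removed from a construction of the present kind.

\medskip

The proof has two halves. Say that an action is \emph{of finite type} if it is faithful and transitive, has finitely generated point stabilisers, and has finitely many orbits on pairs. For finitely presented groups these are the transitive actions of type (A) of \cite{Zar}. The first half is the following.

\begin{thm}\label{T: action}
Every finitely generated amenable group with solvable word problem embeds in a finitely presented amenable group that has an action of finite type.
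\end{thm}

Without the word ``amenable'' this is proved in \cite{OA2}, using elementary matrix groups over infinite rings. We use instead subgroups of unrestricted wreath products over Houghton groups, and present them in terms of their germs at infinity, in the spirit of \cite{BHM}. A reversible counter machine derives the relations of the given group from commutation relations, and these are reduced to finitely many by Baumslag's trick \cite{Bau}. As in \cite{OA1}, central errors are removed by controlling second homology.

In the second half we build a self-similar group $B$ from the action in Theorem \ref{T: action}. Like the mother groups of \cite{BKN,MB}, it is generated by a rooted and a directed subgroup. The group $E$ is an ascending HNN extension of $B$, as in Grigorchuk's example \cite{Gri}. For a group of tree automorphisms the level stabilisers would prevent $E'$ from being simple. We therefore make $B$ contain a second ascending HNN extension of itself, which mixes the levels as the shift does in Hall's wreath powers \cite{Hall62}. Amenability follows from a self-improving estimate in the tradition of \cite{BV,Kai}, carried out with product vectors as in \cite{JM,JNS}.

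Section \ref{S: Houghton} introduces Houghton extensions and studies their presentations. Theorem \ref{T: action} is proved in Section \ref{S: action}. In Section \ref{S: selfsimilar} we construct $E$ and establish simplicity and amenability, and in Section \ref{S: fp} we show that $E$ is finitely presented.

\section{Houghton extensions}\label{S: Houghton}

\subsection{Preliminary notions}

We write $\N=\{0,1,\dots\}$ and $[g,h]=ghg^{-1}h^{-1}$. The group of finitely supported permutations of a set $I$ is $\FSym(I)$. If $Q$ acts on $I$, then in $\Gamma^I\rtimes Q$ we have $(qfq^{-1})(p)=f(q^{-1}p)$. The finitely supported functions form the subgroup $\Gamma^{(I)}$, and $\Gamma\wr_IQ=\Gamma^{(I)}\rtimes Q$. The function equal to $\gamma$ at $p$ and to $1$ elsewhere is denoted $[\gamma]_p$.

Suppose that $\Gamma$ has a finite generating set $\Sigma$ and that the action of $Q$ on $I$ is of finite type. Then $\Gamma\wr_IQ$ is the quotient of $\Gamma*Q$ by finitely many relations \cite{Cor}. They say that $\Sigma$ commutes with generators of a stabiliser $Q_p$, and with $q\Sigma q^{-1}$ for representatives $q$ of the non-trivial double cosets of $Q_p$. These relations do not depend on the relations of $\Gamma$.

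We will use Hall's theorem \cite{Hall54} that every normal subgroup of a finitely generated metabelian group is the normal closure of a finite set.

Say that a group has \emph{property} (H) if its integral homology groups $H_1$ and $H_2$ are finitely generated. Finitely presented groups have (H).

\begin{lemma}\label{L: H}
\begin{enumerate}
\item If $N\unlhd\Gamma$, both $N$ and $\Gamma/N$ have \textup{(H)}, and $\Gamma/N$ is finitely generated, then $\Gamma$ has \textup{(H)}.
\item If $\Gamma$ has \textup{(H)} and $I$ is countably infinite, then $\Gamma\wr_I\FSym(I)$ has \textup{(H)}.
\item Let $\Gamma_0\to\Gamma$ be onto, where $\Gamma_0$ is finitely presented and $\Gamma$ has \textup{(H)}. Then it factors through a finitely presented quotient $\wt\Gamma$ of $\Gamma_0$ such that $N=\ker(\wt\Gamma\to\Gamma)$ satisfies $N=[N,\wt\Gamma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1 and 2 we use the Lyndon--Hochschild--Serre spectral sequence. Part 1 follows because $H_0(Q;A)$ and $H_1(Q;A)$ are finitely generated whenever the group $Q$ and the abelian group $A$ are. For part 2, recall that $H_1$ and $H_2$ of $\FSym(I)$ have order two. By Shapiro's lemma $E^2_{1,1}=H_1(\Gamma)\otimes\Z/2$, and by the K\"unneth formula $E^2_{0,2}$ is a quotient of $H_2(\Gamma)\oplus(H_1(\Gamma)\otimes H_1(\Gamma))$. For part 3, let $N_0=\ker(\Gamma_0\to\Gamma)$. The exact sequence $H_2(\Gamma)\to N_0/[N_0,\Gamma_0]\to H_1(\Gamma_0)$ shows that the middle group is finitely generated. Kill lifts of its generators.
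\end{proof}

\begin{defin}
A group is \emph{admissible} if it is finitely generated, amenable, has (H), and has an action of finite type.
\end{defin}

If $\Gamma$ is admissible, so is $\Gamma\wr\Z/n$, with the imprimitive action.

\subsection{Houghton extensions and their presentations}

Let $m\geq2$ and let $I=\{*\}\sqcup R_0\sqcup\dots\sqcup R_m$, where $R_\alpha=\{\alpha\}\times\N$ is a \emph{ray}. The \emph{Houghton group} $\Ho$ consists of the permutations of $I$ that are eventually translations on each ray. Houghton groups are amenable. They are finitely generated if there are at least two rays, and finitely presented if there are at least three \cite{Brown}. In particular the action of $\Ho$ on $I$ is of finite type. For $1\le\alpha\le m$ let $t_\alpha\in\Ho$ be the shift
\[
\cdots\mapsto(0,1)\mapsto(0,0)\mapsto(\alpha,0)\mapsto(\alpha,1)\mapsto\cdots.
\]
The $t_\alpha$ give a basis of $\Ho/\FSym(I)\cong\Z^m$.

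\begin{defin}
Let $\Gamma$ be finitely generated. For $1\le\alpha\le m$ let $\F_\alpha$ be a finite, possibly empty, set of functions $I\to\Gamma$ that are trivial outside $R_\alpha$, and let $\F=\bigsqcup\F_\alpha$. The group
\[
W=\langle\Gamma\wr_I\Ho,\ \F\rangle\le\Gamma^I\rtimes\Ho
\]
is a \emph{Houghton extension} of $\Gamma$. Its subgroup $\Phi=\Gamma\wr_I\FSym(I)$ is normal. The \emph{germ group} $\Lambda_\alpha$ is the image of $\langle\F_\alpha,t_\alpha\rangle$ in $W/\Phi$.
\end{defin}

An element of $W/\Phi$ is determined by its behaviour far out on $R_1,\dots,R_m$. Therefore $W/\Phi=\Lambda_1\times\dots\times\Lambda_m$.

\begin{lemma}\label{L: admissible}
If $\Gamma$ is admissible and the germ groups are amenable and have \textup{(H)}, then $W$ is admissible.
\end{lemma}

\begin{proof}
Finite generation and amenability are clear, and (H) follows from Lemma \ref{L: H}. Let $\Gamma$ act on $\Omega$ with finite type. Then $W$ acts faithfully on $I\times\Omega$, and already $\Gamma\wr_I\Ho$ is transitive with finitely many orbits on pairs. The stabiliser of $(*,\omega)$ is $\Gamma_\omega\times W_*$, where $W_*$ is the pointwise stabiliser of $\{*\}\times\Omega$. The finitely generated subgroup $\langle\Gamma\wr_{I\setminus\{*\}}\Ho_*,\F\rangle$ of $W_*$ contains $W_*\cap\Phi$ and maps onto $W/\Phi$, so it equals $W_*$.
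\end{proof}

Let $\wt\Gamma$ be a finitely presented group mapping onto $\Gamma$ with kernel $N$. The free product of $\wt\Gamma\wr_I\Ho$ with the free group on $\F$ maps onto $W$. A \emph{cover} of $W$ over $\wt\Gamma$ is an intermediate quotient $\wt W$ in which each $f\in\F_\alpha$ commutes with $\F_\beta$ for all $\beta\ne\alpha$, and with all elements of $\wt\Gamma\wr_I\Ho$ supported outside $R_\alpha$. These elements form a finitely generated group, so finitely presented covers exist. Adding to a cover relations that hold in $W$ gives another cover.

Fix a cover. Let $J\unlhd\wt\Gamma$ be the kernel of the map $\gamma\mapsto[\gamma]_p\in\wt W$, which does not depend on $p$. For $p\neq *$ let $\Phi_p$ be the image in $\wt W$ of $\wt\Gamma\wr\operatorname{Sym}\{*,p\}$.

\begin{defin}
An element $g\in\wt W$ \emph{has value} $\gamma\in\wt\Gamma$ \emph{at} $p\ne*$ if $ghg^{-1}=[\gamma]_p\,h\,[\gamma]_p^{-1}$ for every $h\in\Phi_p$.
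\end{defin}

An element may have no value, or several, at a given point. We have the following rules.
\begin{itemize}
\item[(V1)] Values at $p$ are compatible with products and inverses. The element $[\gamma]_p$ has value $\gamma$ at $p$ and value $1$ elsewhere, and $f\in\F_\alpha$ has value $1$ outside $R_\alpha$.
\item[(V2)] Let $\theta=kh$, where $k\in\wt\Gamma^{(I)}$ is trivial at $*$ and $h\in\Ho$ fixes $*$. If $g$ has value $\gamma$ at $p$, then $\theta g\theta^{-1}$ has value $u\gamma u^{-1}$ at $hp$, where $u=k(hp)$.
\item[(V3)] If $g$ has both values $\gamma$ and $\gamma'$ at $p$, then $[\gamma^{-1}\gamma',\wt\Gamma]\subset J$.
\end{itemize}
The first is immediate. The second holds because $\theta$ conjugates $\Phi_p$ to $\Phi_{hp}$ and $[\gamma]_p$ to $[u\gamma u^{-1}]_{hp}$. The third holds because $[\gamma^{-1}\gamma']_p$ centralises $\Phi_p$, which contains $[\wt\Gamma]_p$.

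\begin{prop}\label{P: presentation}
Let $\wt W$ be a cover in which $N\subset J$ and every $f\in\F$ has a value at every $p\neq*$. Then the image $\wt\Phi$ of $\wt\Gamma\wr_I\FSym(I)$ is normal in $\wt W$. If for every $\alpha$ a set of defining relations of $\Lambda_\alpha$, on the generators $\F_\alpha\cup\{t_\alpha\}$, holds in $\wt W/\wt\Phi$, then $\wt W=W$.
\end{prop}

\begin{proof}
The groups $\Phi_p$ generate $\wt\Phi$, and each $f\in\F$ normalises each of them. So $\wt\Phi$ is normal. Since $N\subset J$, it maps isomorphically onto $\Phi$. The quotient $\wt W/\wt\Phi$ is generated by the images of the groups $\langle\F_\alpha,t_\alpha\rangle$, and these images commute with one another. Under the last assumption we obtain a homomorphism $\prod\Lambda_\alpha\to\wt W/\wt\Phi$ inverse to the natural map.
\end{proof}

Any single relation of $\Lambda_\alpha$ can be made to hold in $\wt W/\wt\Phi$ by adding one relation to the cover, because in $W$ the relator equals an element of $\Phi$.

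\begin{cor}\label{C: constant}
If $\Gamma$ and the germ groups are finitely presented and every $f\in\F_\alpha$ is constant on $R_\alpha$, then $W$ is finitely presented.
\end{cor}

\begin{proof}
Take $\wt\Gamma=\Gamma$. If $f$ equals $\gamma$ on $R_\alpha$, add the relation
\begin{equation}\label{E: constant}
f=[\gamma]_{(\alpha,0)}\,t_\alpha ft_\alpha^{-1}.
\end{equation}
By (V1), (V2) and induction on $n$, the element $f$ has value $\gamma$ at $(\alpha,n)$. Now add the finitely many germ relations and apply Proposition \ref{P: presentation}.
\end{proof}

\subsection{Commutation schemes}

Let $U$ be a finite subset of a group and $t$ an element. Write $x_i=t^ixt^{-i}$ for $x\in U$. The \emph{scheme} $(U,t)$ is the family of relations
\[
[x_i,y_j]=1\qquad(x,y\in U,\ i,j\in\Z).
\]
A group is \emph{presented by schemes} if it is the quotient of a finitely presented group by finitely many schemes. The next lemma is Baumslag's trick.

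\begin{lemma}\label{L: Baumslag}
Let $\sigma$ be the endomorphism of the free group on $U\sqcup\{t\}$ given by $\sigma(t)=t$ and $\sigma(x)=x_0x_1$ for $x\in U$. The scheme $(U,t)$ is equivalent to the relations $[x,y]=1$ and $\sigma^j([x,y_1])=1$, for $x,y\in U$ and $j\geq0$.
\end{lemma}

\begin{proof}
These relations clearly follow from the scheme. Conversely, assume them, and suppose inductively that $x_i$ and $y_{i'}$ commute for all $x,y\in U$ whenever $|i-i'|\le j$. We have $\sigma^j(x)=x_0u$ and $\sigma^j(y_1)=vy_{j+1}$, where $u$ and $v$ involve only indices between $1$ and $j$. Hence $1=\sigma^j([x,y_1])=[x_0,y_{j+1}]$.
\end{proof}

\begin{prop}\label{P: schemes}
An admissible group $\Gamma$ that is presented by schemes has a finitely presented admissible Houghton extension.
\end{prop}

\begin{proof}
By Lemma \ref{L: H} we can write $\Gamma=\wt\Gamma/N$, where $\wt\Gamma$ is finitely presented, $N=[N,\wt\Gamma]$, and $N$ is normally generated by finitely many schemes $(U,t)$. We may assume that the elements of each $U$ commute in $\wt\Gamma$.

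Use one ray $R_\alpha$ for each scheme, adding rays without functions if needed to have $m\ge2$. On $R_\alpha$ place the constant function $T$ with value $t$ and, for $x\in U$, the function $F_x(\alpha,j)=\sigma^j(x)$, evaluated in $\Gamma$. Put $s=t_\alpha$ and $o=(\alpha,0)$. The following relations hold in the resulting group $W$:
\begin{equation}\label{E: Baumslag}
T=[t]_o\,sTs^{-1},\qquad F_x=[x]_o\,s(F_xTF_xT^{-1})s^{-1},\qquad [F_x,F_y]=[F_x,TF_yT^{-1}]=1.
\end{equation}
Thus $\Lambda_\alpha$ is a quotient of the finitely presented group
\[
\langle U,t,s\mid s^{-1}ts=t,\ s^{-1}xs=x_0x_1,\ [x,y]=[x,y_1]=1\quad(x,y\in U)\rangle.
\]
In this group the $x_i$ generate an abelian subgroup $A$, by Lemma \ref{L: Baumslag}. The increasing union $\bigcup_n s^nAs^{-n}$ is normal with abelian quotient, so the group is metabelian. By Hall's theorem $\Lambda_\alpha$ is finitely presented, and by Lemma \ref{L: admissible} $W$ is admissible.

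Take a finitely presented cover over $\wt\Gamma$ in which \eqref{E: Baumslag} holds. By (V1), (V2) and induction on $j$, the elements $T$ and $F_x$ have values $t$ and $\sigma^j(x)$ at $(\alpha,j)$. So the identity has value $\sigma^j([x,y_1])$ there. By (V3) all the elements $\sigma^j([x,y_1])$ are central modulo $J$. They normally generate $N$ by Lemma \ref{L: Baumslag}, so $N=[N,\wt\Gamma]\subset J$. Add the finitely many germ relations and apply Proposition \ref{P: presentation}.
\end{proof}

\section{Finitely presented amenable permutation groups}\label{S: action}

In this section $G$ is a finitely generated amenable group with solvable word problem. By Proposition \ref{P: schemes}, Theorem \ref{T: action} will follow once we embed $G$ in an admissible group presented by schemes.

\subsection{Preliminary embeddings}

\begin{lemma}\label{L: K0}
$G$ embeds in an admissible group $K_0$ with solvable word problem.
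\end{lemma}

\begin{proof}
We enlarge $G$ four times. Each step preserves amenability. It also preserves solvability of the word problem, since the elements have evident finite descriptions on which the group law is computable.

Let $G_1\le G^\Z\rtimes\Z$ be the semidirect product of $\Z$ with the functions that are trivial near $-\infty$ and constant near $+\infty$. It is finitely generated, and its commutator subgroup contains $[G]_0\cong G$.

Let $G_2$ consist of the elements $(g_1,\dots,g_5)\varpi$ of $G_1\wr A_5$ with $g_1\cdots g_5\in G_1'$. It contains a copy of $G_1'$. Put $d_{ij}(g)=[g]_i[g^{-1}]_j$. The commutator of $d_{12}(g)$ and $d_{13}(h)$ is $[g,h]$ in the first coordinate. Hence $G_2$ is generated by $A_5$ and the $d_{12}(g)$, with $g$ in a finite generating set of $G_1$. It is perfect, because $d_{12}(g)=[d_{13}(g),(1\,2)(4\,5)]$.

Let $A$ be the group of right-continuous step functions $\mathbb R\to G_2$ with bounded support and dyadic breakpoints. Let $G_3=A\rtimes BS(1,2)$, where $BS(1,2)$ acts by the maps $z\mapsto2^kz+r$ with $r\in\Z[1/2]$. This group is finitely generated. As $A$ is a directed union of finite powers of the perfect group $G_2$, we have $H_1(A)=0$, and $H_2(A)$ is the group of step functions with values in $H_2(G_2)$. Its coinvariants vanish, since every interval of length $2^k$ is equivalent to each of its halves (this is the doubling argument of \cite{BDH}). The spectral sequence shows that $G_3$ has (H).

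Finally let $K_0=\FSym(G_3\sqcup\{\infty\})\rtimes G_3$, with $G_3$ acting by left translations. It is finitely generated and has (H) by Lemma \ref{L: H}. Its action on $G_3\sqcup\{\infty\}$ is faithful and $2$-transitive, and the stabiliser $\FSym(G_3)\rtimes G_3$ of $\infty$ is finitely generated.
\end{proof}

The next proposition encodes the relations of $K_0$ in a single sequence of conjugates, which can be split into three commuting families.

\begin{prop}\label{P: sequence}
There are an admissible group $\Gamma=\wt\Gamma/N$ containing $G$, with $\wt\Gamma$ finitely presented, an element $\mu\in\Gamma$ of order $4$, a sequence $(x_n)_{n\ge0}$ in $\wt\Gamma$, and a computable sequence
\[
\lambda_n=(u_n,u_n',\epsilon_n)\in\wt\Gamma\times\wt\Gamma\times\{1,2,3\}
\]
taking finitely many values, with the following properties.
\begin{enumerate}
\item $x_{n+1}=u_nx_nu_n^{-1}$.
\item The elements $\delta_n=x_{n+1}^{-1}u_n'x_nu_n'^{-1}$ lie in $N$, and $N$ is normally generated by the commutators $[\delta_n,\gamma]$ with $n\geq0$ and $\gamma\in\wt\Gamma$.
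\item In $\Gamma$ we have $x_n^5=1$ and $\mu x_n\mu^{-1}=x_n^2$, and $x_n$ commutes with $x_{n'}$ whenever $\epsilon_n=\epsilon_{n'}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The groups.} Write $K_0=\wt K_0/N_0$, with $\wt K_0$ finitely presented and $N_0=[N_0,\wt K_0]$. Let $s_1,\dots,s_{m-1}$ be a symmetric generating set of $\wt K_0$. After adding finitely many relations, each $s_i$ has the same order in $\wt K_0$ as in $K_0$. Let $K=K_0\wr\Z/5$, with $K_0$ identified with the coordinate $0$, and let $s_m=c$ generate the top group $\Z/5$.

Let $\Gamma_1$ be the Houghton extension of $K$ with one function $g_i$ on each ray $R_i$, $1\le i\le m$, namely the constant $s_i$. Its germ groups are $\langle s_i\rangle\times\Z$. We keep the notation $I,\Ho,t_i$ for this extension.

Let $\Gamma_2$ be the Houghton extension of $\Gamma_1$ with three rays, in which ray number $1$ carries the constant functions $\bar h$, for $h$ in a finite generating set of $\Ho$ containing the $t_i$, and there are no other functions. Its germ groups are $\Ho\times\Z$ and $\Z$. Let $v\in\Gamma_2$ be the shift into ray number $1$. Finally let $\Gamma=\Gamma_2\wr\Z/4$. By Lemma \ref{L: admissible}, $\Gamma$ is admissible.

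Define $\wt K,\wt\Gamma_1,\wt\Gamma_2,\wt\Gamma$ in the same way, starting from $\wt K_0$. By Corollary \ref{C: constant}, $\wt\Gamma$ is finitely presented. The germ groups are the same in the two towers. Hence the kernel $N$ of $\wt\Gamma\to\Gamma$ is the direct sum of the copies of $N_0$ in all the coordinates, and these copies are conjugate.

\emph{The sequence.} For $y\in\wt K$, $z\in I$ and $k\in\N$, put $\langle y;z,k\rangle=[[y]_z]_{(1,k)}\in\wt\Gamma_2$. Conjugation by $\bar t_i$ replaces $z$ by $t_iz$, and conjugation by $v$ replaces $k$ by $k+1$. If $k=0$ and $z\in R_i$, conjugation by $e_i=[g_i]_{(1,0)}$ replaces $y$ by $s_iys_i^{-1}$.

Enumerate the words in $s_1,\dots,s_{m-1}$ that are trivial in $K_0$. Spell each of them from right to left and follow it by the letter $s_m$. This gives a computable sequence $s_{i_1},s_{i_2},\dots$. Call $k$ a \emph{test} if $i_k=m$. Define $w_k\in\wt K_0$ by $w_0=1$, by $w_k=w_{k-1}$ if $k$ is a test, and by $w_k=s_{i_k}w_{k-1}$ otherwise. The elements $w_k$ with $k$ a test generate $N_0$. Put
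\[
y_k=w_kcw_k^{-1},\qquad o=(0,0)\in I,\qquad z_k=t_{i_k}^k\,o=(i_k,k-1).
\]
We define a sequence $\xi_0,\xi_1,\dots$ in $\wt\Gamma_2$ by successive conjugations, grouped in rounds $k=1,2,\dots$. With $i=i_k$, round $k$ is
\begin{multline*}
\langle y_{k-1};o,k\rangle\xrightarrow{\ \bar t_i^{\,k}\ }\langle y_{k-1};z_k,k\rangle\xrightarrow{\ v^{-k}\ }\langle y_{k-1};z_k,0\rangle\longrightarrow\langle y_k;z_k,0\rangle\\
\xrightarrow{\ v^{k+1}\ }\langle y_k;z_k,k+1\rangle\xrightarrow{\ \bar t_i^{\,-k}\ }\langle y_k;o,k+1\rangle.
\end{multline*}
Powers are applied one factor at a time. The middle step is conjugation by $1$ if $k$ is a test, and by $e_i$ otherwise. Let $u_n$ be the conjugator leading from $\xi_n$ to $\xi_{n+1}$. Put $u'_n=e_m$ at the middle step of a test, and $u_n'=u_n$ at all other steps.

Each $\xi_n$ has one of the three forms
\[
\langle y_{k-1};z,k\rangle,\qquad\langle y_{k-1};z_k,j\rangle,\qquad\langle y_k;z_k,j\rangle,
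\]
and we let $\epsilon_n$ record such a form, read off from the position of $\xi_n$ in its round. The points $z_k$ are distinct. So two elements of the same form are either equal or supported on different coordinates, and they commute.

Put $x_n=(\xi_n,\xi_n^2,\xi_n^4,\xi_n^3)\in\wt\Gamma_2^4\le\wt\Gamma$, and regard $u_n,u_n'$ as diagonal elements of $\wt\Gamma_2^4$. Since $\xi_n^5=1$, a generator $\mu$ of $\Z/4$ conjugates every $x_n$ to its square. This gives 1 and 3.

The element $\delta_n$ is trivial except at the middle step of a test $k$. There it lies in $N$, because $y_k=c$ in $K$. Its first component is $\langle y_k^{-1}cy_kc^{-1};z_k,0\rangle$, and in $\wt K$ we have
\[
y_k^{-1}cy_kc^{-1}=[w_k^{-1}]_{-1}\,[w_k^2]_0\,[w_k^{-1}]_1.
\]
Taking commutators of $\delta_n$ with a suitable coordinate copy of $\wt K_0$, we obtain all the elements $[w_k^{-1},g]$, $g\in\wt K_0$, in that copy. As $k$ runs over the tests, such elements normally generate $[N_0,\wt K_0]=N_0$. This gives 2.
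\end{proof}

\subsection{A reversible machine}

An \emph{affine machine} consists of a finite set $Q$ of states and finitely many \emph{rules}
\[
(q,an+b)\longmapsto(q',a'n+b')\qquad(n\in\N),
\]
where $q\ne q'$, $a,a'\geq1$ and $b,b'\geq0$. We require the domains of the rules to be pairwise disjoint, and likewise their ranges. The rules then define a partial injection of the set $Q\times\N$ of \emph{configurations}. A configuration outside its range is a \emph{source}. We also require that every configuration lies on the forward orbit of a source. Note that the set of sources is the union of a finite set and finitely many arithmetic progressions.

\begin{lemma}\label{L: machine}
Let $(\lambda_n)$ be a computable sequence in a finite set. There are an affine machine, a source $z_0$, a labelling $\kappa$ of the states, and a set of rules called \emph{active}, with the following property. The forward orbit of $z_0$ uses active rules infinitely often, and if $(q,k)$ lies on this orbit after exactly $n$ active steps, then $\kappa(q)=\lambda_n$.
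\end{lemma}

\begin{proof}
Counter machines compute all computable functions \cite{Minsky}. So there is a deterministic counter machine that starts with zero counters and runs forever as follows. It holds $\lambda_n$ in its finite control, which defines $\kappa$. It computes $\lambda_{n+1}$, and then replaces $\lambda_n$ by $\lambda_{n+1}$ in a transition that we call active. Every transition requires some counters to be zero and some to be positive, and adds a fixed vector to the counters. A counter is only decreased by one, and only when it is required to be positive.

We make the ranges of the transitions disjoint by recording the history, following \cite{Ben,Mor}. Number the transitions $0,\dots,r-1$ and add two counters $g,h$. If transition $j$ had target $q'$, let it now also require $g=0$ and lead to a new state $A_j$. Add states $B_{q'}$ and the inactive transitions
\[
\begin{array}{lll}
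A_j\to A_j&\text{if }h>0:& h\mapsto h-1,\ g\mapsto g+1;\\
A_j\to B_{q'}&\text{if }h=0:& h\mapsto h+j;\\
B_{q'}\to B_{q'}&\text{if }g>0:& g\mapsto g-1,\ h\mapsto h+r;\\
B_{q'}\to q'&\text{if }g=0.&
\end{array}
\]
The states $A_j$ and $B_{q'}$ get the label $\kappa(q')$. The detour replaces $h$ by $rh+j$. The two ways of entering $A_j$ are distinguished by whether $g=0$, the ways of entering $B_{q'}$ are distinguished by the value of $h$, and there is only one way of entering $q'$.

Next add a counter that every transition increases, so that backward orbits are finite. Add to the state a bit that every transition flips, so that $q\neq q'$.

Finally assign a different prime to each counter, and let a positive integer represent the vector of its valuations at these primes. Whether a transition applies depends only on the residue of the integer modulo the product of the primes, and the transition multiplies the integer by a fixed rational number. Thus each transition splits into finitely many rules, and we obtain an affine machine. Take $z_0=(q_0,1)$, where $q_0$ is the initial state.
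\end{proof}

\subsection{Proof of Theorem \ref{T: action}}

Apply Lemma \ref{L: machine} to the sequence $(\lambda_n)$ of Proposition \ref{P: sequence}. We form a Houghton extension $W$ of $\Gamma$. Its rays are $R_0$, a ray $R_q=\{q\}\times\N$ for each state $q$, and a ray $R_\infty$ without functions. On $R_q$ we place two functions. The first, $\mu_q$, is constant with value $\mu$. The second, $f_q$, takes the value $x_n$ at the configurations reached from $z_0$ after exactly $n$ active steps, and the value $1$ off the orbit of $z_0$. We also write $f_\infty=1$. Since $\kappa(q)$ determines $\epsilon_n$, the values of $f_q$ commute with one another. So the scheme $(\{f_q\},t_q)$ holds in $W$.

\medskip\noindent\emph{The group $W$ is admissible.}
The germ group $\Lambda_q$ is an extension of $V\rtimes\Z/4$ by $\Z$, where $V$ is a vector space over $\mathbb F_5$ on which a generator of $\Z/4$ acts as the scalar $2$. This generator acts on $H_2(V)=\bigwedge^2V$ as the scalar $4$. Hence $H_1(V\rtimes\Z/4)=\Z/4$ and $H_2(V\rtimes\Z/4)=0$. So $\Lambda_q$ has (H), and Lemma \ref{L: admissible} applies.

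Moreover $\Lambda_q$ is a quotient of the metabelian group generated by $f_q,\mu_q,t_q$ subject to the scheme $(\{f_q\},t_q)$ and
\[
f_q^5=\mu_q^4=[\mu_q,t_q]=1,\qquad\mu_qf_q\mu_q^{-1}=f_q^2.
\]
By Hall's theorem, $\Lambda_q$ is defined by this scheme and finitely many further relations.

\medskip\noindent\emph{Links.}
A \emph{link} consists of two progressions $p_n=(q,an+b)$ and $p_n'=(q',a'n+b')$ on different rays, and an element $u\in\wt\Gamma$, such that
\[
f_{q'}(p_n')=uf_q(p_n)u^{-1}\quad\text{in }\Gamma\qquad(n\geq0).
\]
We use the following finitely many links.
\begin{itemize}
\item Each inactive rule gives a link with $u=1$.
\item Each active rule leaving a state labelled $(u,u',\epsilon)$ gives two links, one with $u$ and one with $u'$.
\item Write the set of sources other than $z_0$ as the union of a finite set and finitely many progressions $(p_n')$. Each progression gives a link with $p_n=(\infty,n)$ and $u=1$.
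\end{itemize}
The first two kinds are links by Proposition \ref{P: sequence}, because a configuration lies on the orbit of $z_0$ if and only if its successor does.

Given a link, define $t\in\Ho$ as follows. It translates the points $(q,k)$ with $k\geq b$ by $a$, and the points $(q',k)$ with $k\geq b'$ by $a'$. It sends the first $a+a'$ points of $R_0$ to the vacated positions, translates the rest of $R_0$ by $-(a+a')$, and fixes all other points. Put
\[
g=f_qf_{q'},\qquad\theta=[u]_{p_0'}\,(p_0\ p_0')\,[u]_{p_0'}^{-1}.
\]
We claim that the scheme $(\{g,\theta\},t)$ holds in $W$. The conjugates $\theta_n=t^n\theta t^{-n}$ have disjoint supports. The conjugates of $g$ commute with one another, because no orbit of $t$ meets both $R_q$ and $R_{q'}$. For $n\geq0$ the relation $[g,\theta_n]=1$ is the defining equation of the link. For $n<0$ it holds because $\theta_n$ is supported in $R_0$.

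\medskip\noindent\emph{The group $W$ is presented by schemes.}
Take a finitely presented cover of $W$ over $\wt\Gamma$. Add the relations \eqref{E: constant} for the functions $\mu_q$, using a lift of $\mu$ to $\wt\Gamma$. Add relations saying that the relevant $f_q$ has value $x_0$ at $z_0$, and value $1$ at each source in the finite set above. These are finitely many relations, since each $\Phi_p$ is finitely generated. Then add the schemes $(\{f_q\},t_q)$ and the schemes of the links.

Consider a link, and suppose that $f_q$ has value $\gamma$ at $p_n$ in this cover. By (V1), so does $g$. By (V2), $g=\theta_ng\theta_n^{-1}$ has value $u\gamma u^{-1}$ at $p_n'$, and by (V1) so does $f_{q'}$. Thus values propagate along links.

It follows that the $f_q$ have values at all sources, and then at all configurations. Along the orbit of $z_0$ they have the values $x_n$. Just after an active step starting from the value $x_n$, we obtain both values $x_{n+1}$ and $u_n'x_nu_n'^{-1}$. By (V3) and part 2 of Proposition \ref{P: sequence}, we get $N\subset J$. Finitely many more relations make the defining relations of all germ groups hold modulo $\wt\Phi$. By Proposition \ref{P: presentation} we have then presented $W$.

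Proposition \ref{P: schemes}, applied to $W$, completes the proof of Theorem \ref{T: action}.\qed

\section{A self-similar group}\label{S: selfsimilar}

From now on $M$ is a finitely presented amenable group with an action of finite type on a set $\Omega$, and $\omega_0\in\Omega$ is a base point. We construct a group $E$ as in Theorem \ref{T: main} with $M\le E'$.

\subsection{Construction}

Let $\Ho$ be the Houghton group of $I=\{*\}\sqcup R_0\sqcup\dots\sqcup R_{10}$. Let $Y=\{1,\dots,14\}$, and let $\Delta$ be the transitive dihedral group generated by
\[
a=(1\ 2)(3\ 4)\cdots(13\ 14),\qquad b=(2\ 3)(4\ 5)\cdots(12\ 13).
\]
The rooted and directed groups will be
\[
P=\Delta\wr_I\Ho,\qquad D=M\times\Ho\times\Z\times\Z/2.
\]
Both are finitely presented and amenable. We identify $a,b$ with $[a]_*,[b]_*$, so that $P=\langle\Ho,a,b\rangle$. The action of $P$ on $X=I\times Y$ is of finite type. Put $x_0=(*,6)$.

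Let $B$ be a quotient of $P*D$ and $\psi$ an injective endomorphism of $B$. Define
\[
C=\langle B,\tau\mid\tau g\tau^{-1}=\psi(g)\rangle,\qquad L=(B\wr_\Omega M)\times C.
\]
The group $L$ contains two commuting copies of $B$, given by $g^{(1)}=[g]_{\omega_0}$ and $g^{(2)}=g\in C$. We define homomorphisms $\rho_i\colon D\to L$ and points $y_i\in Y$ by the table
\[
\begin{array}{c|cccccccccc}
i&1&2&3&4&5&6&7&8&9&10\\\hline
\rho_i(D)&\langle a\rangle^{(1)}&\langle a\rangle^{(2)}&\Ho^{(1)}&\Ho^{(2)}&D^{(1)}&D^{(2)}&M&\langle\tau\rangle&\langle b\rangle^{(1)}&\langle b\rangle^{(2)}\\
y_i&1&1&7&7&8&8&9&9&14&14
\end{array}
\]
Here $\rho_5(d)=d^{(1)}$ and $\rho_6(d)=d^{(2)}$, and the other $\rho_i$ are given by projection to the corresponding factor of $D$. The groups $\rho_i(D)$ generate $L$.

For $d\in D$ let $f_d\colon X\to L$ equal $\rho_i(d)$ on $R_i\times\{y_i\}$ for $1\le i\le10$, and $1$ elsewhere. Conjugation by an element of $P$ changes $f_d$ at finitely many points only, so $f_d$ normalises $L\wr_XP$. Put
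\[
\T(B,\psi)=(L\wr_XP)\rtimes D,
\]
where $d$ acts as conjugation by $f_d$. The quotient of this group by $L^{(X)}$ is $P\times D$. We have
\begin{equation}\label{E: commutator}
[d,t_i]=[\rho_i(d)]_{((i,0),y_i)},
\end{equation}
so $\T(B,\psi)$ is generated by $P$ and $D$, and its commutator subgroup contains $L^{(X)}$.

\begin{prop}\label{P: fixed}
There is a pair $(B,\psi)$ such that the identity maps of $P$ and $D$ induce an isomorphism $B\cong\T(B,\psi)$, and such that the endomorphisms
\[
\chi(g)=[g^{(1)}]_{x_0},\qquad\varphi(g)=[g^{(2)}]_{x_0}
\]
of $B$ satisfy $\psi=\varphi\circ\chi$.
\end{prop}

\begin{proof}
Consider the alphabet $X\times(\Omega\sqcup\N)$ and its letters $\lf=(x_0,0)$ and $\rt=(x_0,\omega_0)$. Let $Z$ be the set of right-infinite words in which no letter $(x,n)$ with $n\geq1$ is immediately followed by $\lf\rt$. Let $Z_\infty$ be the quotient of $\N\times Z$ by the identifications $(n,z)=(n+1,\lf\rt z)$. Each of its points has a unique representative $(n,z)$ in which $n=0$ or $z$ does not begin with $\lf\rt$. Reading the first letter therefore gives a bijection
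\[
Z=X\times Z_1,\qquad\text{where }Z_1=(\Omega\times Z)\sqcup Z_\infty.
\]
Let $M$ act on $Z_1$ through the coordinate $\Omega$, and let $\tau$ act on $Z_\infty$ by $(n,z)\mapsto(n,\lf\rt z)$. For a permutation $g$ of $Z$, let $g^{(1)}$ act as $g$ on $\{\omega_0\}\times Z$, and let $g^{(2)}$ act as $g$ on $\{0\}\times Z\subset Z_\infty$. All these permutations fix the rest of $Z_1$. For a word $w$ in $\lf,\rt$, let $g@w$ be the permutation $wz\mapsto wg(z)$ of $Z$ that is trivial outside $wZ$. Then
\begin{equation}\label{E: tau}
\tau g^{(2)}\tau^{-1}=(g@\lf\rt)^{(2)}.
\end{equation}

Let $P$ act on $Z=X\times Z_1$ through $X$. Let $D$ act by the recursive formula $d(x,u)=(x,f_d(x)u)$. To see that this defines an action, call a letter \emph{neutral} if it is $(x,\omega_0)$ with $x\in R_5\times\{8\}$, or $(x,0)$ with $x\in R_6\times\{8\}$. On the set of words whose first letter is not neutral, the formula involves no recursion and defines an action of $D$ that preserves this set. For a neutral letter $e$ the formula says $d(ez)=ed(z)$. So $d$ skips the longest neutral prefix and acts on what remains, and it fixes words that consist of neutral letters only.

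Let $B$ be the group of permutations of $Z$ generated by $P$ and $D$. Formula \eqref{E: commutator} holds for these permutations. Hence $B$ contains $\chi(g)=g@\rt$ and $\varphi(g)=g@\lf$ for all $g\in B$. Put $\psi(g)=g@\lf\rt$. By \eqref{E: tau} the group $L$ acts on $Z_1$.

This action is faithful. That is clear for $B\wr_\Omega M$. An element $\tau^{-i}g\tau^j$ of $C$ that acts trivially has $i=j$, because $\tau$ maps $\{0\}\times Z$ properly into itself, and then $g=1$. Thus $L^X\rtimes P$ acts faithfully on $Z$, and $B$ is its subgroup generated by $L\wr_XP$ and the $f_d$. As $f_d$ has infinite support for $d\neq1$, this subgroup is $\T(B,\psi)$.
\end{proof}

We fix this pair $(B,\psi)$ and its action on $Z$, and define
\[
E=\langle B,t\mid tgt^{-1}=\varphi(g)\rangle=S\rtimes\langle t\rangle,\qquad S=\bigcup_{n\geq0}t^{-n}Bt^n.
\]
The group $S$ contains a copy of $L$, and hence of $M$. The \emph{degree} of an element of $E$ is its image in $E/S=\Z$.

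The element $\tau_0=[\tau]_{x_0}\in B$ satisfies $\tau_0\varphi(g)\tau_0^{-1}=\varphi\psi(g)=\varphi^2\chi(g)$. Therefore
\begin{equation}\label{E: t'}
\chi(g)=t'gt'^{-1}\quad(g\in B),\qquad\text{where }t'=t^{-2}\tau_0t.
\end{equation}
So $B$ is conjugated into itself by an element of degree $1$ and also by an element of degree $-1$. This is what makes $S$ simple.

\subsection{Simplicity}

\begin{lemma}\label{L: cells}
Every non-trivial normal subgroup of $B$ contains $B@w$ for some word $w$ in $\lf,\rt$.
\end{lemma}

\begin{proof}
Give $Z$ the topology induced by the product of discrete alphabets. The description of $P$ and $D$ above shows that $B$ acts by homeomorphisms. We claim that every non-empty open set contains a set $g(wZ)$, with $g\in B$ and $w$ a word in $\lf,\rt$.

For a letter $e=(x,j)$, define $\beta_e\colon Z\to Z=X\times Z_1$ by $\beta_e(z)=(x,(j,z))$. Using $P$, $M$ and $\tau$, we see that $\beta_e$ equals $g\beta_\rt$ or $g\beta_\lf$ for some $g\in B$. Moreover $\beta_\lf g=\varphi(g)\beta_\lf$ and $\beta_\rt g=\chi(g)\beta_\rt$. Hence the image of any composition of maps $\beta_e$ has the form $g(wZ)$. Now let $e_1\cdots e_k$ be a prefix of a word in $Z$, and let $e=(x,\omega_0)$ with $x\neq x_0$. The letter $e$ occurs in no forbidden pattern. So the image of $\beta_{e_1}\cdots\beta_{e_k}\beta_e$ consists of words beginning with $e_1\cdots e_k$. This proves the claim.

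Consequently a non-trivial normal subgroup contains an element $h$ that moves some $wZ$ off itself. We now use the classical double commutator argument (see \cite[\S2]{MB}). For $g,g'\in B@w$ we have $[[g,h],g']=[g,g']$. So the normal subgroup contains $B'@w$. This contains $B@w\lf$, because $\varphi(B)\le L^{(X)}\le B'$.
\end{proof}

\begin{prop}\label{P: simple}
The group $S$ is simple and equals $E'$. Every non-trivial normal subgroup of $E$ contains $S$.
\end{prop}

\begin{proof}
Let $N\unlhd S$ be non-trivial. After conjugating by a power of $t$ we may assume that $N\cap B\neq1$. By Lemma \ref{L: cells}, $N$ contains some $B@w$, and so it contains $B@w\rt^n$ for all $n$. Let $k$ be the number of letters $\lf$ in $w$ minus the number of letters $\rt$. By \eqref{E: t'}, the group $B@w\rt^n$ is the conjugate of $B$ by an element of degree $k-n$. It is therefore conjugate in $S$ to $t^{k-n}Bt^{n-k}$. Letting $n\to\infty$ we get $N=S$. Being simple and non-abelian, $S$ is perfect, so $S=E'$.

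A normal subgroup of $E$ that does not contain $S$ centralises $S$. For large $n$, an element of degree $k\neq0$ conjugates $t^{-n}Bt^n$ onto $t^{k-n}Bt^{n-k}$. This is a different subgroup, because $\varphi(B)\neq B$. Hence the centraliser of $S$ lies in $S$, and is trivial.
\end{proof}

\begin{remark}\label{R: limit}
No finitely generated amenable group of permutations of a set $Z'\supset Z$ that contains $B$, acting trivially outside $Z$, is simple. Indeed, take an invariant mean on the union of the supports of its generators. The elements whose support has mean zero form a normal subgroup, which cannot contain all the generators. It does contain $\varphi(B)$, because $\lf Z$ has infinitely many disjoint translates.
\end{remark}

\subsection{Amenability}

A unitary representation of a countable group is \emph{tempered} if it is weakly contained in the regular representation. A \emph{tempered state} is a function $g\mapsto\langle gv,v\rangle$, where $v$ is a unit vector in a tempered representation. We use the following standard facts; see \cite[Appendices F and G]{BHV}.
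\begin{itemize}
\item Tempered states form a convex set that is compact for pointwise convergence. A group is amenable if and only if the constant function $1$ is tempered.
\item Temperedness is preserved by restriction, induction, direct sums and outer tensor products. A representation of an increasing union of groups is tempered if its restrictions to these groups are.
\item If $N\unlhd\Gamma$ has amenable quotient and a representation $\Pi$ of $\Gamma$ is tempered on $N$, then $\Pi$ is tempered. Indeed $\Pi$ is weakly contained in $\Pi\otimes\ell^2(\Gamma/N)$, which is induced from $\Pi|_N$.
\end{itemize}

For a tempered state $\xi$ on $B$, put
\[
\mathcal E(\xi)=(1-\xi(a))+(1-\xi(b))\in[0,4].
\]
Let $\St(c)$ be the compact convex set of tempered states $\xi$ on $B$ that are equal to $1$ on $\Ho\cup D$ and satisfy $\mathcal E(\xi)\le c$. For $y\in Y$, let $A_y\le L$ be generated by the groups $\rho_i(D)$ with $y_i=y$. Each $A_y$ is trivial or a direct product of two amenable groups.

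\begin{lemma}\label{L: product}
Let $v_1,\dots,v_{14}$ be unit vectors in a tempered representation of $L$, with $v_y$ fixed by $A_y$. Then there is $\xi\in\St(4)$ such that
\[
\xi([l]_{x_0})=\langle lv_6,v_6\rangle\quad(l\in L),\qquad\mathcal E(\xi)\le\sum_{y=1}^{13}\bigl(1-|\langle v_y,v_{y+1}\rangle|^2\bigr).
\]
\end{lemma}

\begin{proof}
Form the infinite tensor product of copies of the representation indexed by $X$, with reference vector $v_y$ at each point $(p,y)$. An element $fh$ of $B\le L^X\rtimes P$ acts on it by permuting the factors according to $h$, and then applying $f(x)$ to the factor $x$. This is well defined, because for all but finitely many $x$ the permutation $h$ preserves the $Y$-coordinate of $x$ and $f(x)$ fixes the reference vector. The representation is tempered on $L^{(X)}$, and hence on $B$.

Let $\xi$ be the state of the product of the reference vectors. This vector is fixed by $\Ho$ and $D$. The numbers $\xi(a)$ and $\xi(b)$ are the products of $|\langle v_y,v_{y+1}\rangle|^2$ over odd and over even $y$, respectively. The estimate follows.
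\end{proof}

Say that $c$ is \emph{flexible} if $\St(c)\neq\varnothing$ and, for all $\eta,\eta'\in\St(c)$, there is $\xi\in\St(c)$ with
\[
\xi\circ\chi=\eta,\qquad\xi\circ\psi=\eta'.
\]

\begin{lemma}\label{L: four}
The number $4$ is flexible.
\end{lemma}

\begin{proof}
Let $\eta,\zeta$ be any tempered states on $B$. Inducing from $B^{(1)}\times B^{(2)}$ gives a tempered representation of $L$ with a unit vector $v_6$ whose state restricts to $\eta$ and $\zeta$ on the two copies of $B$. Add the tempered representations $\ell^2(L/A_y)$ to obtain the other vectors $v_y$. Since $A_6$ is trivial, Lemma \ref{L: product} applies, and gives $\xi\in\St(4)$ with $\xi\circ\chi=\eta$ and $\xi\circ\varphi=\zeta$.

Apply this once to find $\zeta$ with $\zeta\circ\chi=\eta'$, and once more to the pair $\eta,\zeta$. Then $\xi\circ\psi=\xi\circ\varphi\circ\chi=\eta'$.
\end{proof}

\begin{lemma}\label{L: half}
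If $c$ is flexible, so is $c/2$.
\end{lemma}

\begin{proof}
Given $\eta,\eta'\in\St(c)$, we find $\xi\in\St(c/2)$ with $\xi\circ\chi=\eta$ and $\xi\circ\psi=\eta'$. This is enough.

Put $\kappa_0=\eta'$, and choose successively $\kappa_{n+1}\in\St(c)$ with $\kappa_{n+1}\circ\chi=\eta'$ and $\kappa_{n+1}\circ\psi=\kappa_n$. A limit point $\zeta$ of the averages $(\kappa_1+\dots+\kappa_n)/n$ satisfies
\[
\zeta\in\St(c),\qquad\zeta\circ\chi=\eta',\qquad\zeta\circ\psi=\zeta.
\]
So $\zeta$ extends to a $\tau$-invariant tempered state on $\bigcup_n\tau^{-n}B\tau^n$. The associated cyclic representation extends to a tempered representation of $C$ in which $\tau$ fixes the cyclic vector. Similarly, the infinite tensor product over $\Omega$ of the cyclic representation of $\eta$ is a tempered representation of $B\wr_\Omega M$, in which $M$ fixes the product vector.

Take the outer tensor product of these two representations, and let $v$ be the product of the two distinguished vectors. Then $v$ is fixed by $A_7$, $A_8$ and $A_9$. Add a copy of the regular representation of $L$.

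The projection of $v$ to the $A_1$-fixed vectors has squared norm
\[
\frac{1+\eta(a)}2\cdot\frac{1+\zeta(a)}2=\cos^2\theta_a
\]
for some $\theta_a\in[0,\pi/2]$. So there is an $A_1$-fixed unit vector $v_1$ with $\langle v_1,v\rangle=\cos\theta_a$. (If the projection is zero, take $v_1$ in the regular representation.) Define $\theta_b$ and $v_{14}$ in the same way, using $A_{14}$. We have
\[
\sin^2\theta_a+\sin^2\theta_b\le\tfrac12\bigl(\mathcal E(\eta)+\mathcal E(\zeta)\bigr)\le c.
\]
Put $v_6=v_7=v_8=v_9=v$. Let $v_2,\dots,v_5$ divide the great circle arc from $v_1$ to $v$ into five equal parts, and let $v_{10},\dots,v_{13}$ do the same for the arc from $v$ to $v_{14}$. Since $\theta^2\le\frac52\sin^2\theta$ on $[0,\pi/2]$, the state $\xi$ given by Lemma \ref{L: product} satisfies
\[
\mathcal E(\xi)\le5\sin^2\frac{\theta_a}5+5\sin^2\frac{\theta_b}5\le\frac{\theta_a^2+\theta_b^2}5\le\frac c2.
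\]
Finally $\xi\circ\chi=\eta$ and $\xi\circ\varphi=\zeta$, so that $\xi\circ\psi=\zeta\circ\chi=\eta'$.
\end{proof}

\begin{prop}\label{P: amenable}
The groups $B$, $S$ and $E$ are amenable.
\end{prop}

\begin{proof}
By Lemmas \ref{L: four} and \ref{L: half}, the sets $\St(4/2^n)$ are non-empty. By compactness, so is $\St(0)$. A state in $\St(0)$ equals $1$ on the generating set $\Ho\cup D\cup\{a,b\}$, and hence on all of $B$. So $B$ is amenable. Therefore the increasing union $S$ and its cyclic extension $E$ are amenable.
\end{proof}

\section{Finite presentation}\label{S: fp}

\begin{prop}\label{P: fp}
The group $E$ is finitely presented.
\end{prop}

\begin{proof}
\emph{The relations.} Fix finite presentations of $P$, $D$ and $M$. Choose words in the generators of $P*D$ representing $\tau_0$, the elements $[m]_{x_0}$ for the generators $m$ of $M$, and the elements $\varphi(g)$ and $\chi(g)$ for the generators $g$ of $P*D$. By substitution we also get words for the elements $\psi(g)$. Let $\wt E$ be the quotient of $P*D*\langle t\rangle$ by the following two finite sets of relations, all of which hold in $E$. Write $\wt B$ for the subgroup of $\wt E$ generated by $P$ and $D$.

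The first set says that $t$ and $t'=t^{-2}\tau_0t$ conjugate each generator $g$ to the chosen words for $\varphi(g)$ and $\chi(g)$. It ensures that $\wt B$ has injective endomorphisms $\wt\varphi$, $\wt\chi$ and $\wt\psi=\wt\varphi\wt\chi$ lifting $\varphi$, $\chi$ and $\psi$.

To describe the second set, note that $\T(\wt B,\wt\psi)$ is obtained from
\[
\wt B^{(1)}*\wt B^{(2)}*M*\langle\tau\rangle*P*D
\]
by finitely many relations. They define the two wreath products, the HNN extension and the direct product, and they give the action of the generators of $D$ on the generators of the outer wreath product. They can be written down from the chosen words, without knowing the relations of $\wt B$. The second set consists of these relations and those of $M$. In it, $g^{(1)}$, $g^{(2)}$, $m$ and $\tau$ are replaced by the chosen words for $\chi(g)$, $\varphi(g)$, $[m]_{x_0}$ and $\tau_0$.

We thus have a homomorphism $\Theta\colon\T(\wt B,\wt\psi)\to\wt B$ that is the identity on $P$ and $D$ and satisfies
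\[
\Theta([g^{(1)}]_{x_0})=\wt\chi(g),\qquad\Theta([g^{(2)}]_{x_0})=\wt\varphi(g)\qquad(g\in\wt B).
\]
It lifts the isomorphism $\T(B,\psi)\to B$. It suffices to prove that $\wt B\to B$ is injective, for then the relations of the HNN extension $E$ hold in $\wt E$.

\emph{Injectivity.} A \emph{term of depth $k$} is an expression $w(g)$, where $g\in P\cup D$ and $w$ is a composition of $k$ maps from $\{\wt\varphi,\wt\chi\}$. The \emph{complexity} of a product of terms is the pair (number of terms, sum of their depths), ordered lexicographically. We show by induction on complexity that a product of $n$ terms that is trivial in $B$ is trivial in $\wt B$. This is clear if all terms have depth zero and lie in $D$, since $D$ embeds in $B$. Assume that this is not the case.

Lift the product to an element $h\in\T(\wt B,\wt\psi)$ term by term. Terms of depth zero lift to themselves, $\wt\chi w(g)$ lifts to $[w(g)^{(1)}]_{x_0}$, and $\wt\varphi w(g)$ lifts to $[w(g)^{(2)}]_{x_0}$. Then $\Theta(h)$ is the given product, and $h$ has trivial image in $\T(B,\psi)$. In particular $h$ is a finitely supported function from $X$ to $\wt L=(\wt B\wr_\Omega M)\times\wt C$, where $\wt C$ is the HNN extension of $\wt B$ along $\wt\psi$.

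Fix $x\in X$. The value $h(x)$ is a product of $n$ factors, one for each term:
\begin{itemize}
\item a term of depth zero in $P$ contributes the identity;
\item a term of depth zero in $D$ contributes an element of $M$, a power of $\tau$, or a term of depth zero in one of the two copies of $\wt B$;
\item a term of depth $k\geq1$ contributes the identity, or a term of depth $k-1$ in one of the two copies.
\end{itemize}
As $h(x)$ is trivial in $L$, its image in $M$ is trivial and its exponent sum in $\tau$ is zero. Its first component therefore lies in $\wt B^{(\Omega)}$, and each coordinate of this component is a product of some of the terms contributed to the first copy. Its second component is conjugate in $\wt C$ to the product of the terms contributed to the second copy, each replaced by its image under a non-negative power of $\wt\psi$. These powers can all be taken to be zero if no non-trivial power of $\tau$ was contributed.

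Each of the products of terms just obtained is trivial in $B$ and has at most $n$ terms. Suppose that one of them has exactly $n$ terms. Then every original term contributed a term to it. So no power of $\tau$ occurred, and no original term was of depth zero in $P$. By our assumption some original term then had positive depth, and the sum of the depths has decreased. In all cases the complexity is smaller, so by induction these products are trivial in $\wt B$. Hence $h(x)=1$ for all $x$, and $\Theta(h)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}]
Assume (i). By Theorem \ref{T: action}, $G$ embeds in a finitely presented amenable group $M$ with an action of finite type. The group $E$ constructed from $M$ has all the required properties, by Propositions \ref{P: simple}, \ref{P: amenable} and \ref{P: fp}.

Assume (ii). Then $G$ is amenable. Fix a non-trivial $s\in E'$. A word in the generators of $G$ is non-trivial if and only if $s$ lies in its normal closure in $E$. Since $E$ is finitely presented, both the trivial and the non-trivial words can be enumerated. So $G$ has solvable word problem.
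\end{proof}

\end{document}
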